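\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{times}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\newtheorem{addendum}[letterthm]{Addendum}
\numberwithin{equation}{section}

\def\G{\Gamma}
\def\La{\Lambda}
\def\wh{\widehat}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\F{\mathbb{F}}
\def\B{\mathcal{B}}
\def\D{\mathcal{D}}
\def\ns{\vartriangleleft}
\def\<{\langle}
\def\>{\rangle}
\def\SL{{\rm SL}}
\def\GL{{\rm GL}}
\def\SO{{\rm SO}}
\def\Spin{{\rm Spin}}
\def\Hom{{\rm Hom}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}

\title{Grothendieck pairs of compact aspherical 2-complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct a compact, non-positively curved 2-complex $X$ with residually finite fundamental group, and infinitely many local isometries $X_n\to X$ from compact 2-complexes, so that each map $\pi_1X_n\to\pi_1X$ induces an isomorphism of profinite completions but no two of the groups $\pi_1X_n$ are commensurable. We also construct infinitely many residually finite groups with compact classifying spaces, each of which embeds properly in itself and in all the others by maps that induce isomorphisms of profinite completions. In contrast, we prove that Grothendieck's problem has a positive solution for virtually compact special groups.
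\end{abstract}

\section{Introduction}

Write $\wh\G$ for the profinite completion of a group $\G$. A \emph{Grothendieck pair} is a monomorphism $u:P\hookrightarrow\G$ of residually finite groups for which $\wh u:\wh P\to\wh\G$ is an isomorphism. The pair is \emph{proper} if $u$ is not onto. Grothendieck \cite{gro} asked whether there is a proper pair of finitely presented groups. Platonov and Tavgen \cite{PT} found finitely generated examples, and Bridson and Grunewald \cite{BG} found finitely presented ones. Bridson \cite{B} then showed that a single finitely presented $\G$ can form Grothendieck pairs with infinitely many non-isomorphic finitely presented subgroups: its \emph{strong profinite genus} can be infinite.

The subgroups in \cite{BG,B} are fibre products over infinite groups, and the method controls their classifying spaces only in low dimensions. Recent work has produced further infinite families of finitely generated groups with a common completion \cite{BRS,BR2}, including uncountable families of type FP \cite{V}. But we know of no earlier proper Grothendieck pair in which both groups are \emph{of type F}, that is, have compact classifying spaces. We shall prove that Bridson's theorem holds for groups of type F, and that it does so in dimension 2 and in the presence of non-positive curvature.

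\begin{letterthm}\label{main}
There exist a compact, non-positively curved 2-complex $X$, with $\G=\pi_1X$ residually finite, and a recursive sequence of local isometries $X_n\to X$ from compact, non-positively curved 2-complexes, with the following properties. Each of the induced maps $P_n=\pi_1X_n\hookrightarrow\G$ is a proper Grothendieck pair, and $P_m$ is abstractly commensurable with $P_n$ only if $m=n$.
\end{letterthm}

The dimension cannot be lowered, because neither member of a proper Grothendieck pair of finitely generated groups can be free \cite{JL}. If one allows higher dimensions and drops the curvature condition, then the genus can be infinite upwards as well as downwards, and a group can form a proper pair with itself.

\begin{letterthm}\label{mutual}
There exist pairwise non-isomorphic, residually finite groups $\La_1,\La_2,\dots$ of type F such that for all $m$ and $n$, including $m=n$, there is a proper Grothendieck pair $\La_n\hookrightarrow\La_m$.
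\end{letterthm}

The residual nilpotence obtained in the addendum to Bridson's theorem is also compatible with type F.

\begin{addendum}\label{addend}
There exists a residually torsion-free-nilpotent group $\G$ of type F with infinitely many non-isomorphic subgroups of type F whose inclusions induce isomorphisms of both profinite and pro-nilpotent completions.
\end{addendum}

We use neither the Rips construction nor infinite groups without finite quotients. Instead we look for a separable subgroup $A<K$ with \emph{finite} quotients that cannot be detected in the finite quotients of $K$. We amalgamate $K$ with a group of the form $V\rtimes A$ and then replace $V$ by a subgroup of finite index. This preserves type F and, for suitable choices, does not alter the profinite completion (Section \ref{s:amalg}). The role played here by the condition $H_2=0$ is borrowed from \cite{PT}. For Theorem \ref{main}, the pair $(K,A)$ comes from the congruence subgroup property of a spinor group; such groups were used to produce non-isomorphic groups with a common completion in \cite{aka,KKRS}. Theorem \ref{mutual} and Addendum \ref{addend} rest on an elementary construction (Section \ref{s:prod}).

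The ambient groups in \cite{B} can be taken to be special, in the sense of Haglund and Wise \cite{HW}. It is therefore natural to ask for a version of Theorem \ref{main} in which $X$ and the $X_n$ are special cube complexes. There is no such version: not even one proper pair exists.

\begin{letterthm}\label{special}
Let $P$ and $\G$ be virtually compact special groups, for example hyperbolic groups that act properly and cocompactly on {\rm CAT(0)} cube complexes. If a homomorphism $u:P\to\G$ induces an isomorphism of profinite completions, then $u$ is an isomorphism.
\end{letterthm}

The proof (Section \ref{s:special}) builds on Kielak's work on virtual fibring \cite{K} and Fisher's work on the cohomological dimension of kernels \cite{F2,F3}. We do not settle whether there is a proper pair of hyperbolic groups that are not both cubulated. Nor do we settle whether there is a proper pair with $\G$ virtually compact special and $P$ merely of type F.

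\section{Amalgams and invisible quotients}\label{s:amalg}

Fix a group $K$ and a subgroup $A<K$. A subgroup of $A$ will be called \emph{$K$-open} if it has the form $A\cap K_0$, with $K_0\ns K$ of finite index. Recall that $A$ is \emph{separable} if it is the intersection of the subgroups $AK_0$. Given a group $V$ on which $A$ acts by automorphisms, we define
$$\La(V)=K\ast_A(V\rtimes A).$$
If $K$, $A$ and $V$ are of type F, then so is $\La(V)$. An equivariant homomorphism $f:V\to V'$ induces a homomorphism $\La(f):\La(V)\to\La(V')$. By the normal form theorem for amalgams, if $f$ is injective then so is $\La(f)$, and in that case $\La(f)$ is onto only if $f$ is.

\begin{prop}\label{p:iso}
If $f$ induces an isomorphism $V/[V,A_0]\to V'/[V',A_0]$ for every $K$-open subgroup $A_0$, then $\La(f)$ induces an isomorphism of profinite completions.
\end{prop}

\begin{proof}
Let $K_0\ns K$ have finite index and put $A_0=A\cap K_0$. The quotient of $\La(V)$ by the normal closure of $K_0$ is
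$$(K/K_0)\ast_{A/A_0}\big((V/[V,A_0])\rtimes (A/A_0)\big),$$
and similarly for $V'$. So $\La(f)$ induces an isomorphism between these quotients. Every homomorphism from $\La(V)$ or $\La(V')$ to a finite group $G$ kills some such $K_0$. Hence $\Hom(\La(V'),G)\to\Hom(\La(V),G)$ is a bijection for every finite $G$, as required.
\end{proof}

\begin{prop}\label{p:rf}
Let $K$ be residually finite and let $A$ be separable. Suppose that each $v\in V\smallsetminus\{1\}$ survives in a finite $A$-equivariant quotient of $V$ on which some $K$-open subgroup acts trivially. Then $\La(V)$ is residually finite.
\end{prop}

\begin{proof}
Since $\La(V)$ retracts onto $K$, we need only consider elements $g\notin K$. Write $g$ as an alternating product of syllables from $K\smallsetminus A$ and $(V\rtimes A)\smallsetminus A$. Choose a quotient $\overline V$ as in the statement in which the $V$-coordinates of all syllables of the second kind survive. Then choose $K_0$ so small that $A_0=A\cap K_0$ acts trivially on $\overline V$ and no syllable of the first kind lies in $AK_0$. The image of $g$ in $(K/K_0)\ast_{A/A_0}(\overline V\rtimes (A/A_0))$ is reduced, hence non-trivial. This amalgam of finite groups is virtually free, hence residually finite.
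\end{proof}

We say that an epimorphism $\theta:A\to S$ onto a finite group is \emph{invisible} in $K$ if $\theta(A_0)=S$ for every $K$-open subgroup $A_0$. Its fibre product
$$C_\theta=\{(a,b)\in A\times A\mid\theta(a)=\theta(b)\}$$
has index $|S|$ in $A\times A$. It contains the diagonal, which we identify with $A$ in the following amalgams.

\begin{thm}\label{t:crit}
Let $K$ be residually finite, let $A<K$ be separable, and let $\theta:A\to S$ be invisible in $K$. If $S\neq 1$ and $H_1(S,\Z)=H_2(S,\Z)=0$, then
$$K\ast_A C_\theta\hookrightarrow K\ast_A(A\times A)$$
is a proper Grothendieck pair. If $K$ and $A$ are of type F, then so are both amalgams, and
\begin{equation}\label{e:chi}
\chi(K\ast_AC_\theta)=\chi(K)-\chi(A)+|S|\,\chi(A)^2 .
\end{equation}
\end{thm}

\begin{proof}
Let $A$ act on itself and on $V=\ker\theta$ by conjugation. Then $A\times A$ is the semidirect product of $A\times\{1\}$ and the diagonal, while $C_\theta$ is the semidirect product of $V\times\{1\}$ and the diagonal. So the map in question is the proper inclusion $\La(V)\hookrightarrow\La(A)$. Proposition \ref{p:rf}, applied with the quotients $A/A_0$, shows that $\La(A)$ is residually finite.

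Let $A_0$ be $K$-open. By Proposition \ref{p:iso}, we must show that $V/[V,A_0]\to A/[A,A_0]$ is bijective. It is onto because $\theta([A,A_0])=[S,S]=S$. For injectivity, note that $A=VA_0$, so $[A,A_0]=[V,A_0][A_0,A_0]$. The five-term sequence of $1\to V\cap A_0\to A_0\to S\to1$ contains
$$0=H_2(S,\Z)\to (V\cap A_0)/[V\cap A_0,A_0]\to H_1(A_0,\Z).$$
Therefore $V\cap[A_0,A_0]=[V\cap A_0,A_0]\subset[V,A_0]$, and $V\cap[A,A_0]=[V,A_0]$.

The last assertion holds because $C_\theta$ has index $|S|$ in $A\times A$.
\end{proof}

\section{A lattice in a 2-dimensional building}\label{s:lattice}

We refer to \cite{PlR} for the standard facts about $S$-arithmetic groups used in this section. Consider the form $f=x_1^2+\dots+x_5^2$ over $\Q$. It is positive definite and has Witt index 2 over $\Q_3$. So $\SO(f)$ is split over $\Q_3$, and its Bruhat--Tits building $\B$ is a 2-dimensional CAT(0) simplicial complex in which each edge lies in exactly four triangles. The group $\SO(f,\Z[1/3])$ is a cocompact lattice in $\SO(f,\Q_3)$.

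Choose a torsion-free $\{\infty,3\}$-arithmetic subgroup of $\Spin(f,\Q)$ that maps into $\SO(f,\Z[1/3])$. It maps isomorphically onto a subgroup of finite index, which we call $K$. This group is linear, hence residually finite. It has property (T), being a lattice in a simple group of rank 2. It acts freely and cocompactly on $\B$. If $Y=K\backslash\B$ has $c_i$ cells of dimension $i$, then $4c_1=3c_2$, so
$$\chi(K)=c_0+c_2/4>0.$$

We need the following case of the congruence subgroup property, which goes back to Kneser \cite{Kn}. For the formulation in five or more variables, due to Rapinchuk and Tomanov, see \cite[Section 9.5]{PlR}.

\begin{thm}\label{t:csp}
Let $g$ be a non-degenerate quadratic form over $\Q$ in at least five variables, with Witt index at least 2 over $\Q_p$. Then the $\{\infty,p\}$-congruence kernel of $\Spin(g)$ is central, and in particular abelian.
\end{thm}

\begin{lem}\label{l:section}
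If $n\ge14$, then $\SL_n(\F_2)$ is not a quotient of a subgroup of any finite quotient of $K$.
\end{lem}

\begin{proof}
By Theorem \ref{t:csp}, and because $\Spin(f)\to\SO(f)$ has central kernel, the natural map $\wh K\to\prod_{q\neq3}\GL_5(\Z_q)$ has soluble kernel. The kernel of $\GL_5(\Z_q)\to\GL_5(\F_q)$ is pro-$q$. So a non-abelian simple section of a finite quotient of $K$ is a section of $\GL_5(\F_q)$ for some prime $q\ne3$.

A 3-subgroup of $\GL_5(\F_q)$ is monomial over $\overline\F_q$. It therefore has an abelian normal subgroup of rank at most 5 with quotient a 3-subgroup of ${\rm Sym}(5)$, and so it can be generated by 6 elements. The same is then true of the 3-subgroups of any section of $\GL_5(\F_q)$. But the simple group $\SL_n(\F_2)$ contains $\SL_2(\F_2)^7$, and hence $(\Z/3)^7$.
\end{proof}

Let $\sigma={\rm diag}(1,1,1,-1,-1)\in\SO(f,\Z)$. Let $A$ be the group of elements of $K$ that commute with $\sigma$, and let $T\subset\B$ be the fixed point set of $\sigma$.

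\begin{lem}\label{l:tree}
The subgroup $A$ is separable in $K$ and is a finitely generated, non-abelian free group. The set $T$ is a convex tree on which $A$ acts freely and cocompactly.
\end{lem}

\begin{proof}
Centralisers in the residually finite group $\SO(f,\Z[1/3])$ are separable, so $A$ is separable in $K$. Since $\sigma$ is a simplicial isometry, $T$ is a convex subcomplex of the barycentric subdivision of $\B$.

The identity component of the centraliser of $\sigma$ in $\SO(f)$ is
$$Z=\SO(x_1^2+x_2^2+x_3^2)\times\SO(x_4^2+x_5^2).$$
Over $\Q_3$ the first factor is ${\rm PGL}_2$ and the second is an anisotropic torus, so the building of $Z$ is a 4-regular tree. Prasad and Yu \cite{PY} prove that if a finite group of automorphisms of a reductive group over a local field has order prime to the residue characteristic, then its fixed set in the building is the building of the connected centraliser. Thus $T$ is this tree. Finally, $A$ is commensurable with $Z(\Z[1/3])$, which is cocompact in $Z(\Q_3)$ because the forms are definite. So $A$ acts cocompactly on $T$, and it acts freely because $K$ acts freely on $\B$.
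\end{proof}

\section{The proof of Theorem \ref{main}}\label{s:proof}

Let $K$ and $A$ be as in Section \ref{s:lattice}. For $n\ge14$, the group $S_n=\SL_n(\F_2)$ is simple and has trivial Schur multiplier \cite{St}. It is generated by an elementary matrix and the permutation matrix of an $n$-cycle. We define $\theta_n:A\to S_n$ by sending two members of a fixed basis of $A$ to these matrices and the other members to 1.

If $A_0=A\cap K_0$ is $K$-open, then $\theta_n(A_0)$ is normal in $S_n$. It is not trivial, for otherwise $S_n$ would be a quotient of $A/A_0<K/K_0$, contrary to Lemma \ref{l:section}. So $\theta_n$ is invisible, and Theorem \ref{t:crit} provides proper Grothendieck pairs
$$P_n:=K\ast_AC_{\theta_n}\hookrightarrow\G:=K\ast_A(A\times A).$$

We now build the complexes. The finite metric graph $\Theta=A\backslash T$ comes with a local isometry $\iota:\Theta\to Y$. Let $W$ be $\Theta\times\Theta$ with the product metric scaled by $1/\sqrt2$, so that the diagonal $\delta:\Theta\to W$ is a locally isometric embedding. Form $X$ from $Y\sqcup W$ by attaching $\Theta\times[0,1]$, using $\iota$ at one end and $\delta$ at the other. After subdivision, $X$ is a compact, piecewise Euclidean 2-complex with fundamental group $\G$. Because the attaching maps are local isometries, $X$ is non-positively curved \cite[II.11.13]{BH}.

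Let $W_n\to W$ be the finite covering corresponding to $C_{\theta_n}$. This subgroup contains the diagonal, so $\delta$ lifts to $\delta_n:\Theta\to W_n$. Form $X_n$ in the same way as $X$, with $(W_n,\delta_n)$ in place of $(W,\delta)$. It is a compact, non-positively curved 2-complex with fundamental group $P_n$, and it is constructed algorithmically from $\theta_n$.

The covering $W_n\to W$ extends by the identity to a map $X_n\to X$ inducing $P_n\hookrightarrow\G$. At points outside $W_n\smallsetminus\delta_n(\Theta)$, this map takes small balls isometrically onto small balls. At a point of $W_n\smallsetminus\delta_n(\Theta)$, it takes a small ball isometrically onto a ball in $W$. Now $W$ is locally convex in $X$, since the cylinder is attached to it along a locally convex subspace. Thus $X_n\to X$ is a local isometry. It remains to prove the following.

\smallskip
\noindent\emph{Claim:} If $P_m$ and $P_n$ have isomorphic subgroups of finite index, then $m=n$.
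\smallskip

A non-trivial subgroup of $P_n$ with property (T) fixes a vertex of the Bass--Serre tree \cite{W}. It cannot lie in a conjugate of $C_{\theta_n}$, because every non-trivial finitely generated subgroup of $A\times A$ maps onto $\Z$. It therefore fixes exactly one vertex, and the stabiliser of this vertex is a conjugate of $K$.

Let $H<P_n$ have finite index $d$. By the preceding paragraph, the subgroups of $H$ that are maximal among those with property (T) are the groups $H\cap gKg^{-1}$, and their $H$-conjugacy classes correspond to the double cosets $HgK$. The sum of the Euler characteristics of representatives of these classes is $d\chi(K)$, whereas $\chi(H)=d\chi(P_n)$. So the ratio $\chi(P_n)/\chi(K)$ is determined by the isomorphism type of $H$. Since $\chi(A)\ne0$, formula (\ref{e:chi}) shows that this ratio determines $|S_n|$, and hence $n$. \qed

\section{Invisible quotients in direct products}\label{s:prod}

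We turn to a source of invisible quotients that requires no arithmetic. For $i=1,2$, let $B_i$ be a residually finite group of type F and let $F_i<B_i$ be a finitely generated free subgroup. In the free product $L=B_1\ast B_2$ we consider
$$F=F_1\ast F_2,\qquad K_1=B_1\ast F_2,\qquad K_2=F_1\ast B_2.$$
In this section and the next two, $K=K_1\times K_2$ and $A<K$ is the diagonal copy of $F$. We identify $A$ with $F$.

\begin{lem}\label{l:prod}
The group $K$ is residually finite and of type F, and $A$ is separable in $K$. Let $\theta:F\to S$ be an epimorphism onto a finite perfect group. Suppose that $\theta(F_i\cap N)$ normally generates $S$ for $i=1,2$ and every $N\ns B_i$ of finite index. Then $\theta$ is invisible in $K$.
\end{lem}

\begin{proof}
Type F and residual finiteness are preserved by free and direct products. Normal forms in $L$ show that $K_1\cap K_2=F$, so $A$ is the intersection of $K$ with the diagonal of $L\times L$. This diagonal is separable because $L$ is residually finite.

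Every subgroup $K_0\ns K$ of finite index contains a product $N_1\times N_2$ with $N_i\ns K_i$ of finite index. The group $\theta(F\cap N_i)$ is normal in $S$ and contains $\theta(F_i\cap N_i)$, so it equals $S$. As $A\cap K_0$ contains $F\cap N_1\cap N_2$, which contains $[F\cap N_1,F\cap N_2]$, we conclude that $\theta(A\cap K_0)\supset[S,S]=S$.
\end{proof}

\section{The proof of Theorem \ref{mutual}}\label{s:mutual}

We apply Section \ref{s:prod} with the Baumslag--Solitar groups
$$B_i=\<a_i,t_i\mid t_ia_it_i^{-1}=a_i^5\>$$
and $F_i=\<a_i\>$. Let $\rho:A\to\SL_2(\Z)$ be Sanov's faithful representation, $a_1\mapsto\mat1201$, $a_2\mapsto\mat1021$. Its reduction modulo 5 is an epimorphism $\theta$ onto the perfect group $\SL_2(\F_5)$. In any finite quotient of $B_i$, the order $r$ of $a_i$ is prime to 5. Then $\theta(a_i^r)$ has order 5, so it normally generates $\SL_2(\F_5)$. By Lemma \ref{l:prod}, $\theta$ is invisible.

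For $n\ge1$, let $E_n$ be $\Z^2$ with $a_1$ acting by $\mat1{5^n}01$ and $a_2$ acting trivially. Define
$$M_n=\Z^2\otimes E_n,\qquad \La_n=\La(M_n),$$
where $A$ acts on the first tensor factor by $\rho$. Each $\La_n$ is of type F. There is an exact sequence of $A$-modules
\begin{equation}\label{e:ext}
0\to\Z^2\to M_n\to\Z^2\to0
\end{equation}
in which $A$ acts on both ends by $\rho$. Theorem \ref{mutual} follows from the next three lemmas.

\begin{lem}
$\La_n$ is residually finite.
\end{lem}

\begin{proof}
Fix $r\geq 1$ and let $H=\GL(M_n/2^rM_n)$. Since $a_1$ acts unipotently on $M_n$, its image in $H$ has order a power of 2. When $H$ is embedded in ${\rm Sym}(H)$ by the regular representation, this image has the same cycle type as its fifth power, and so is conjugate to it. Hence $F\to{\rm Sym}(H)$ extends to $K_1$. Composing with the projection $K\to K_1$, we see that a $K$-open subgroup acts trivially on $M_n/2^rM_n$. Now apply Proposition \ref{p:rf}.
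\end{proof}

\begin{lem}
For all $m,n\ge1$ there is a proper Grothendieck pair $\La_n\hookrightarrow\La_m$.
\end{lem}

\begin{proof}
The matrix ${\rm diag}(5^{m+1},5^{n+1})$ defines an equivariant map $E_n\to E_m$. Tensoring with the identity gives an equivariant map $f_{mn}:M_n\to M_m$ that is injective and not surjective. The composition $f_{nm}f_{mn}$ is multiplication by $5^{m+n+2}$.

Let $A_0$ be $K$-open. Since $\theta(A_0)=\SL_2(\F_5)$, the coinvariants of $A_0$ on $\F_5^2$ vanish. By (\ref{e:ext}), so do its coinvariants on $M_n/5M_n$. The finitely generated abelian group $M_n/[M_n,A_0]$ is therefore finite of order prime to 5. The same holds for $M_m$, so $f_{mn}$ and $f_{nm}$ induce isomorphisms between these groups. Proposition \ref{p:iso} now applies to $\La(f_{mn})$.
\end{proof}

\begin{lem}
If $\La_m\cong\La_n$ then $m=n$.
\end{lem}

\begin{proof}
Let $D<\La_n$ be isomorphic to $\Z^4$. If $D$ did not fix a vertex of the Bass--Serre tree, it would act by translations on a line, and a copy of $\Z^3$ would fix an edge. This is impossible, as $A$ is free. Neither $K_1$ nor $K_2$ contains $\Z^2$, so $K$ does not contain $\Z^4$. After conjugating, we may thus assume that $D<M_n\rtimes A$.

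The image of $D$ in $A$ is cyclic. If it were generated by $a\neq1$, then $a$ would fix a subgroup of rank 3 in $M_n$. But $\rho(a)\ne1$, so by (\ref{e:ext}) the subgroup fixed by $a$ has rank at most 2. Thus $D<M_n$, and the conjugates of $M_n$ are the maximal copies of $\Z^4$ in $\La_n$.

Since $M_n$ fixes a unique vertex, its normaliser is $M_n\rtimes A$. So the isomorphism type of $\La_n$ determines the image of $A$ in $\GL(M_n)\cong\GL_4(\Z)$ up to conjugacy. In particular, it determines the order $c_n(r)$ of ${\rm End}_A(M_n/5^rM_n)$ for every $r$.

The group $[A,A]$ acts trivially on $E_n$ and maps onto $\SL_2(\F_5)$. By Nakayama's lemma, its image under $\rho$ spans the ring of $2\times2$ matrices over $\Z/5^r$. Hence the $A$-endomorphisms of $M_n/5^rM_n$ are the maps $1\otimes e$, where $e$ is a matrix over $\Z/5^r$ that commutes with $\mat1{5^n}01$. It follows that $c_n(r)=5^{4r}$ if and only if $r\le n$.
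\end{proof}

\section{Residually nilpotent examples}\label{s:nilp}

We now prove Addendum \ref{addend}. Let $\Phi$ be the free group on $\{x,y\}$ and define $\phi:\Phi\to\Phi$ by $\phi(x)=xyxy^{-1}x^{-1}$ and $\phi(y)=y$. This map induces the identity on the abelianisation. It is injective, because its image is a 2-generator non-abelian free group. The ascending HNN extension
$$B=\<x,y,t\mid txt^{-1}=\phi(x),\ tyt^{-1}=\phi(y)\>$$
is of type F. On each quotient $\Phi/\gamma_c\Phi$ by a term of the lower central series, $\phi$ induces a unipotent automorphism. So $B$ maps onto the torsion-free nilpotent groups $(\Phi/\gamma_c\Phi)\rtimes\<t\>$. These maps separate the elements of $B$, since every element with exponent sum zero in $t$ is conjugate into $\Phi$. Thus $B$ is residually torsion-free-nilpotent, and in particular residually finite.

For each prime $p\ge5$, define an epimorphism $\theta_p:\Phi\to\SL_2(\F_p)$ by $x\mapsto\mat1101$ and $y\mapsto\mat10{-1}1$. These matrices satisfy the relation $xyx=yxy$, so $\theta_p(\phi(x))=\theta_p(y)$ and $\theta_p(\phi(\Phi))$ is cyclic.

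Let $N\ns B$ have finite index. Conjugation by $t$ maps the finite group $\Phi N/N$ injectively to itself, hence onto itself. Therefore $\Phi=\phi(\Phi)(\Phi\cap N)$, and $\SL_2(\F_p)/\theta_p(\Phi\cap N)$ is cyclic. As $\SL_2(\F_p)$ is perfect, this quotient is trivial.

Apply Section \ref{s:prod} with two copies of the pair $(B,\Phi)$. By Lemma \ref{l:prod}, the map $A\to\SL_2(\F_p)$ that restricts to $\theta_p$ on each free factor is invisible. The Schur multiplier of $\SL_2(\F_p)$ is trivial, since its Sylow subgroups are cyclic or quaternion. So Theorem \ref{t:crit} gives Grothendieck pairs of type F
$$P_p\hookrightarrow\G=K\ast_A(A\times A),$$
and the $P_p$ are distinguished by (\ref{e:chi}). An isomorphism of profinite completions induced by a map of finitely generated groups yields an isomorphism of pro-nilpotent completions \cite[Proposition 3.2]{BR}.

It remains to show that $\G$ is residually torsion-free-nilpotent. This property is preserved by free products \cite{M}, so $L$ and $U=L\ast L$ have it. Both $K$ and $A\times A=F\times F$ are subgroups of $L\times L$ that meet the diagonal in exactly $A$. Hence $\G$ embeds in the double of $L\times L$ along its diagonal. This double is $U\rtimes L$, where $L$ acts on each free factor of $U$ by conjugation, and therefore acts trivially on $H_1(U,\Z)$.

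Let $U_c$ be the largest torsion-free quotient of $U$ that is nilpotent of class at most $c$. Let ${\rm IA}(U_c)$ be the group of its automorphisms that act trivially on the abelianisation. Such automorphisms act unipotently on the Mal'cev completion, so $U_c\rtimes{\rm IA}(U_c)$ is torsion-free nilpotent. Every non-trivial element of $U\rtimes L$ survives either in $L$ or in one of the groups $U_c\rtimes{\rm IA}(U_c)$. This proves Addendum \ref{addend}. \qed

\section{Rigidity for special groups}\label{s:special}

A group $G$ is \emph{good}, in the sense of Serre, if $H^*(\wh G,E)\to H^*(G,E)$ is an isomorphism for every finite $G$-module $E$. We also use Agol's class of RFRS (residually finite rationally solvable) groups \cite{agol1}. Both properties pass to subgroups of finite index. Virtually compact special groups are residually finite and virtually of type F \cite{HW}, virtually RFRS \cite{agol1}, and good \cite{Sch,MZ}. They include the cubulated hyperbolic groups \cite{agol2}. So Theorem \ref{special} is a case of the following result.

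\begin{thm}\label{t:good}
Let $P\hookrightarrow\G$ be a Grothendieck pair. If $P$ and $\G$ are good and virtually of type F, and $\G$ is virtually RFRS, then $P=\G$.
\end{thm}

Fix a finite field $k$. Given an epimorphism $\psi:H\to\Z$ with kernel $N$, and $t\in H$ with $\psi(t)=1$, the \emph{Novikov rings} ${\rm Nov}^{+}$ and ${\rm Nov}^-$ consist of the series $\sum t^ir_i$ with $r_i\in kN$ and with $i$ bounded below or above, respectively.

We use two results about a non-trivial, finitely generated RFRS group $G$. The first is due to Jaikin-Zapirain \cite[Corollary 1.3]{J}. The second is Kielak's theorem \cite[Theorem 5.2]{K}, extended to arbitrary fields in \cite{J,F1}; see also \cite[Proposition 3.2]{F2} and \cite[Theorem 7.1]{OS}.
\begin{enumerate}
\item[(i)] The ring $kG$ embeds in a Hughes-free division ring $\D$, which is its universal division ring of fractions. In particular, the rank over $\D$ of a matrix over $kG$ is at least the rank over $k$ of its augmentation.
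\item[(ii)] Let $C$ be a finite complex of finitely generated free $kG$-modules with $\D\otimes_{kG}C$ acyclic. Then there are a subgroup $H<G$ of finite index and an epimorphism $H\to\Z$ for which both complexes ${\rm Nov}^\pm\otimes_{kH}C$ are acyclic.
\end{enumerate}

The next lemma is a variant of Ranicki's finite domination criterion \cite{R}, combined with Fisher's observation that Novikov acyclicity lowers dimension \cite{F2,F3}. We include a proof.

\begin{lem}\label{l:drop}
Let $H$ and $N$ be as above, and let $C$ be a complex of finitely generated projective $kH$-modules in degrees $[0,n]$. If both complexes ${\rm Nov}^\pm\otimes_{kH}C$ are acyclic, then $C$ is homotopy equivalent over $kN$ to a complex of finitely generated projective $kN$-modules in degrees $[0,n-1]$.
\end{lem}

\begin{proof}
Let $M$ be a $kN$-module. The coinduced module $\Pi=\Hom_{kN}(kH,M)$ consists of all formal series $\sum_{i\in\Z}t^i\otimes m_i$. Let $\Pi^+$ and $\Pi^-$ be the submodules in which $i$ is bounded below and above, respectively. There is a natural exact sequence
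$$0\to kH\otimes_{kN}M\to\Pi^+\oplus\Pi^-\to\Pi\to0 .$$
Now $\Pi^\pm$ is a module over ${\rm Nov}^\pm$, and ${\rm Nov}^\pm\otimes_{kH}C$ is contractible. So $\Hom_{kH}(C,\Pi^\pm)$ is acyclic, and we obtain natural isomorphisms
$$H^j\big(\Hom_{kN}(C,M)\big)\cong H^j\big(\Hom_{kH}(C,\Pi)\big)\cong H^{j+1}\big(\Hom_{kH}(C,kH\otimes_{kN}M)\big).$$
The right-hand side commutes with direct limits in $M$. By Brown's criterion \cite{Br}, $C$ is therefore homotopy equivalent over $kN$ to a non-negative complex $C'$ of finitely generated projectives.

The right-hand side also vanishes for all $M$ when $j\ge n$. Taking $M=C'_j/\partial C'_{j+1}$, we see that $C'_j/\partial C'_{j+1}\to C'_{j-1}$ is split injective for $j\ge n$. So $C'$ is exact in these degrees and $C'_{n-1}/\partial C'_n$ is projective. We may thus truncate $C'$ in degree $n-1$.
\end{proof}

\begin{prop}\label{p:acyclic}
Let $G$ be a finitely generated RFRS group and let $C$ be a complex of finitely generated projective $kG$-modules in degrees $[0,n]$. If $E\otimes_{kG}C$ is acyclic for every finite right $kG$-module $E$, then $C$ is acyclic.
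\end{prop}

\begin{proof}
We use induction on $n$, for all $G$ at once, beginning with the zero complex at $n=-1$. If $G$ is trivial, take $E=k$. So assume that $G\ne1$.

Choose finitely generated modules $Q_j$ with $C_j\oplus Q_j$ free. Let $\widetilde C$ be the direct sum of $C$, its shift by one degree, and the complexes ${\rm id}:Q_j\to Q_j$ placed in degrees $j+1$ and $j$. This is a finite complex of finitely generated free modules, and $k\otimes_{kG}\widetilde C$ is acyclic. Comparing the ranks of the boundary maps by means of (i), we see that $\D\otimes_{kG}\widetilde C$ is acyclic. By (ii), there are $H<G$ of finite index and an epimorphism $H\to\Z$, with kernel $N$ say, such that ${\rm Nov}^\pm\otimes_{kH}\widetilde C$ is acyclic. The same is then true of the direct summand ${\rm Nov}^\pm\otimes_{kH}C$. Note that the hypothesis on $C$ also holds over $H$, because finite $kH$-modules induce to finite $kG$-modules.

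Let $C'$ be the $kN$-complex in degrees $[0,n-1]$ given by Lemma \ref{l:drop}. We claim that $C''=kH\otimes_{kN}C'$ satisfies the hypothesis of the proposition over $H$. Write $R=k[H/N]$, a Laurent polynomial ring in one variable. For a finite right $kH$-module $E$,
$$E\otimes_{kH}C''\simeq E\otimes_{kN}C\cong (E\otimes_kR)\otimes_{kH}C=:Z,$$
where $H$ acts diagonally on $E\otimes_kR$. Here $Z$ is a finite complex of finitely generated free modules over the principal ideal domain $R$. For each maximal ideal $\mathfrak m\subset R$, the $kH$-module $E\otimes_kR/\mathfrak m$ is finite, so $Z/\mathfrak mZ$ is acyclic. By the universal coefficient theorem, $H_*(Z)=\mathfrak mH_*(Z)$ for every $\mathfrak m$. Hence $H_*(Z)=0$, proving the claim.

By induction, $C''$ is acyclic. Since $kH$ is free over $kN$, so is $C'$, and therefore so is $C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:good}]
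For any $\G_0<\G$ of finite index, $P\cap\G_0\hookrightarrow\G_0$ is a Grothendieck pair and $P\G_0=\G$. Moreover, every subgroup of finite index in $P$ has the form $P\cap\G_0$. So we may assume that $P$ and $\G$ are of type F and that $\G$ is RFRS.

Take finite free resolutions of $k$ over $kP$ and over $k\G$, and induce the first to $\G$. Let $C$ be the mapping cone of a chain map between the resulting complexes that lifts the augmentation $k[\G/P]\to k$. Then $C$ is a finite complex of finitely generated free $k\G$-modules, and
$$H_1(C)=\ker(k[\G/P]\to k).$$
Since both groups are good and $\wh P\to\wh\G$ is an isomorphism, the restriction $H^*(\G,E)\to H^*(P,E)$ is an isomorphism for every finite left $k\G$-module $E$. In other words, $\Hom_{k\G}(C,E)$ is acyclic. Taking $k$-duals, we see that $C$ satisfies the hypothesis of Proposition \ref{p:acyclic}. Hence $H_1(C)=0$, which means that $P=\G$.
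\end{proof}

\end{document}
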